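\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\begin{document}
\title{A study of Demailly--Semple jets of order six and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Demailly--Semple algebra of order $6$ is not finitely generated in any dimension $n\ge2$. For surfaces this is the first order at which finite generation fails. The proof is a Riemann--Roch computation on a K3 surface, which gives a Schur multiplicity with irrational growth rate. A second argument shows that the unipotent reparametrization group is not a Grosshans subgroup in any higher order either.
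\end{abstract}

\section{Introduction}

\subsection{Geometric context}

Demailly \cite{De} introduced the bundles $E_{k,m}T_X^*$ of invariant jet differentials in order to study entire curves in a complex manifold $X$. One way to reach their cohomology is to find generators of the algebra
\[
A_{k,n}=\bigoplus_m(E_{k,m}T_X^*)_x,\qquad n=\dim X,
\]
and to deduce a decomposition of $Gr^\bullet E_{k,m}T_X^*$ into Schur bundles $\Gamma^\lambda T_X^*$.

Rousseau \cite{Ro} did this for $k=n=3$. His decomposition is indexed by the lattice points of a rational polytope. Merker \cite{Me} found finite systems of generators for $k=n=4$ and for $k=5$, $n=2$. By polarization, $A_{k,n}$ is therefore finitely generated for $k\le4$ and all $n$. Diverio \cite{Di} recently used these descriptions to find obstructions to ampleness.

Finite generation in every order is often called Demailly's conjecture. B\'erczi and Kirwan proposed a proof \cite{BK1}. They later reported a gap in their argument, and obtained finite generation after a twist by suitable characters \cite{BK2}. A proof is also announced in the preprint \cite{Ra}. The results below show that the general statement is false.

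\subsection{Main results}

The first result concerns the Schur decomposition in order $6$.

\begin{mainthm}\label{main}
Let $\dim X\ge2$. As $j\to\infty$, the multiplicity of $\Gamma^{(71j,51j,0,\dots,0)}T_X^*$ in $Gr^\bullet E_{6,274j}T_X^*$ is
\[
\frac{479+450\sqrt2}{48}\,j^3+O(j^2).
\]
Consequently $A_{6,n}$ is not finitely generated for any $n\ge2$.
\end{mainthm}

By Merker's result, the order $6$ is optimal for surfaces. The theorem also excludes any decomposition in order $6$ of the kind found in \cite{Ro,Me}. Indeed, if the summands were indexed by the lattice points of finitely many rational polyhedra, with $m$ and $\lambda$ affine functions of the index, the multiplicity would eventually be a quasi-polynomial with rational coefficients.

The higher orders are treated by a different argument.

\begin{mainthm}\label{high}
If $k\ge7$ and $n\ge k-1$, then $A_{k,n}$ is not finitely generated.
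\end{mainthm}

Let $G'_k\subset GL_k$ be the group of reparametrizations tangent to the identity. It is a Grosshans subgroup, meaning that $\C[GL_k]^{G_k'}$ is finitely generated, for $k\le4$ \cite{Ro,Me}.

\begin{maincor}
The group $G'_k$ is not a Grosshans subgroup of $GL_k$ for any $k\ge6$.
\end{maincor}

We do not decide the remaining order $k=5$ in dimension $n\ge3$, and we do not treat $k\ge7$ in dimension $n<k-1$.

The use of K3 surfaces to produce irrational asymptotic invariants is due to Cutkosky \cite{Cu}, and K\"uronya \cite{Ku} obtained an irrational volume in this way. Here the surface is imposed by the problem, so its nef cone has to be studied. Theorem \ref{high} adapts the classical idea, going back to Rees and Zariski, of using a non-torsion line bundle of degree zero on a curve of genus one. Our curve is cuspidal.

\section{Preliminaries}

\subsection{Differential operators and invariant theory}

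Put $V=t\C[t]/(t^{k+1})$. The group $G'_k$ of substitutions $t\mapsto t+b_2t^2+\dots+b_kt^k$ is a subgroup of $SL(V)$, and $A_{k,n}=\C[V^n]^{G'_k}$. The graded bundle $Gr^\bullet E_{k,m}T_X^*$ is associated with the representation of $GL_n$ on the part of weighted degree $m$. All multiplicities refer to this representation.

We use three standard facts \cite{Gr,PV}.
\begin{enumerate}
\item[(I1)] If a reductive group acts rationally on a finitely generated algebra, then its invariants, and those of a maximal unipotent subgroup, are finitely generated.
\item[(I2)] For $G\subset SL(V)$ and $n\ge k$, the algebra $\C[V^n]^G$ is generated by the determinants and the polarizations of generators of $\C[V^{k-1}]^G$.
\item[(I3)] A Grosshans subgroup of $GL(V)$ has finitely generated invariants on every $V^n$.
\end{enumerate}
The corollary follows from the two theorems and (I3). For $n'\le n$, the algebra $A_{k,n'}$ consists of the invariants of a torus in $A_{k,n}$, so it inherits finite generation. Highest weight vectors of weight $(\lambda_1,\lambda_2,0,\dots,0)$ involve only two components of the curve. It is therefore enough to prove Theorem \ref{main} for $n=2$.

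\subsection{Weighted blow-ups}\label{blow}

Let $\PP=\PP(1,2,3,4)$, with coordinates $x_1,\dots,x_4$. Blow up $p_0=[1:0:0:0]$ with weight $i-1$ on $x_i/x_1^i$. A form of weight $h$ then has order at least $\mu_0$ at $p_0$ exactly when its ordinary degree is at most $h-\mu_0$. Blow up a second smooth point $p_1$ with weights $(w_1,w_2,w_3)$ on chosen local coordinates.

Call the resulting threefold $Y$. Let $E_0,E_1$ be the exceptional divisors and $H_0$ the pull-back of $\OO(1)$. We write
\[
(h;\mu_0,\mu_1)=hH_0-\mu_0E_0-\mu_1E_1 .
\]
The sections of this class are the forms of weight $h$ with order at least $\mu_i$ at $p_i$. We have
\[
H_0^3=\frac1{24},\qquad E_0^3=\frac16,\qquad E_1^3=\frac1{w_1w_2w_3},
\]
the mixed products vanish, and $-K_Y=(10;5,w_1+w_2+w_3-1)$.

We regard $Y$ as a smooth orbifold, so that Weil divisors are Cartier in the orbifold charts. Passing to the coarse space is exact on coherent sheaves.

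\subsection{Vanishing and K3 surfaces}

We use the Kawamata--Viehweg theorem in the following form \cite{KMM}. Let $(Z,\Delta)$ be klt, $f:Z\to Z'$ projective, and $D$ a $\Q$-Cartier Weil divisor. If $D-K_Z-\Delta$ is $f$-nef and $f$-big, then $R^if_*\OO(D)=0$ for $i>0$.

A projective K3 surface has Picard number at most $20$. Inside its positive cone, the nef cone is cut out by the locally finite family of walls orthogonal to the $(-2)$-curves. The curves orthogonal to a nef class of positive square form a Dynkin diagram of type ADE and can be contracted \cite{Hu}.

\section{Algebraic study}

In Sections 3--5 we take $k=6$ and $n=2$.

\subsection{Highest weight vectors}

Put
\[
a=x_2-x_1^2,\qquad b=7x_3-15x_1x_2+8x_1^3,\qquad c=3x_4-7x_1x_3+3x_1^2x_2+x_2^2 .
\]
Then $x_1,a,b,c$ are also homogeneous coordinates on $\PP$, and $a=b=c=0$ is the point $p_1=[1:1:1:1]$. We define $Y$ by giving $a,b,c$ the weights $2,3,4$ at $p_1$. The class $H=(1;0,1)$ is nef, since it is the pull-back of $\OO(1)$ by the morphism $[a:b:c]:Y\to\PP(2,3,4)$.

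\begin{proposition}\label{hw}
The highest weight vectors of weight $(\lambda_1,\lambda_2)$ and weighted degree $m$ in $A_{6,2}$ form the space
\[
H^0\bigl(Y,(h;\,h-\lambda_2,\,h-\lambda_1+\lambda_2)\bigr),\qquad h=m-\lambda_1-2\lambda_2 .
\]
\end{proposition}

\begin{proof}
As in \cite{Ro,Me}, we first invert $f_1'$ and use $f_1$ as parameter. An invariant is then $(f_1')^m$ times a polynomial in the derivatives of $f_2$ with respect to $f_1$. It is fixed by $f_2\mapsto f_2+\gamma f_1$ exactly when the first derivative does not occur. Put
\[
u_i=\frac{1}{(1/2)_{i+2}}\frac{d^{i+2}f_2}{df_1^{\,i+2}}\quad(0\le i\le4),\qquad x_i=\frac{u_i}{u_0},
\]
where $(\cdot)_{i+2}$ is the falling factorial. The candidates of the given weight are
\[
P=(f_1')^mu_0^{\lambda_2}F(x_1,\dots,x_4),
\]
with $F$ of weight $h$ and ordinary degree at most $\lambda_2$. It remains to express that $P$ has no pole along $f_1'=0$.

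Near a general point of this divisor, the Morse lemma with parameters gives a coordinate $t$ in which $f_1=\mathrm{const}+t^2$. The base point is $t=\epsilon$, where $\epsilon$ is a local equation of the divisor. Write $f_2=\sum y_lt^l$ and $\alpha_l=\epsilon^ly_{l+1}/y_1$. Then
\[
u_i=y_1\epsilon^{-3-2i}\Bigl(1-\frac{3\alpha_2}{2i+1}-8\delta_{i0}\alpha_3+\frac{15\alpha_4}{4i^2-1}+O(\epsilon^5)\Bigr).
\]
At the point with coordinates $\epsilon^{2i}x_i$ this gives
\[
a=-\tfrac85\alpha_2+O(\epsilon^3),\quad b=8\alpha_3+O(\epsilon^4),\quad c=-\tfrac{16}7\alpha_4+\mathrm{const}\cdot\alpha_2^2+O(\epsilon^5).
\]
The three leading coefficients are algebraically independent on $\epsilon=0$. Hence the order of $P$ along the divisor is
\[
m-3\lambda_2-2h+\operatorname{ord}_{p_1}F=\operatorname{ord}_{p_1}F-(h-\lambda_1+\lambda_2).\qedhere
\]
\end{proof}

\subsection{Two invariants}

The polynomial identities below are checked by expansion. Put
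\begin{align*}
d&=b^2+64a^3-16ac\\
&=x_1^2x_2^2+48x_2^3-98x_1x_2x_3+48x_1^2x_4+49x_3^2-48x_2x_4,\\
\Theta&=c^2+9ad,\\
\Sigma&=3(x_2x_4-x_3^2)(3x_4-56x_1x_3+50x_2^2)+9x_1^2x_4(16x_1x_3-15x_2^2)\\
&\qquad-296x_1^2x_2x_3^2+430x_1x_2^3x_3-143x_2^5 .
\end{align*}
Both $\Theta$ and $\Sigma$ have ordinary degree $5$, and
\begin{multline}\label{sigma}
49\Sigma=(ac^2+192a^3c-3cd-147a^2d)\\
+b(21d-48ac)\,x_1+(49c^2-192a^2c+21ad)\,x_1^2 .
\end{multline}
Thus both have order $8$ at $p_1$. The strict transforms $T$ of $\{\Theta=0\}$ and $S$ of $\{\Sigma=0\}$ have classes
\[
T=(8;3,8),\qquad S=(10;5,8)=-K_Y .
\]
By Proposition \ref{hw}, the multiplicity in Theorem \ref{main} is
\begin{equation}\label{goal}
h^0\bigl(Y,j(101;50,81)\bigr)=h^0(Y,jH+10jS).
\end{equation}

\section{Geometric study of the anticanonical surface}

\subsection{An elliptic fibration}

\begin{lemma}\label{k3}
The surface $S$ is normal with Du Val singularities, and its minimal resolution $\rho:\tilde S\to S$ is a K3 surface. Complex conjugation sends some class $\delta\in NS(\tilde S)$ with $\delta^2=-12$ to $-\delta$.
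\end{lemma}

\begin{proof}
Set $\xi=x_2/x_1^2$, $v=x_1x_3/x_2^2=1+3/z$ and $1+u=x_2x_4/x_3^2$. Then $\Sigma/x_2^5$ equals
\[
9u(1+u)v^4\xi^2-6uv^2(28v-25)\xi+9uv^2(16v-15)+(v-1)^2(144v-143).
\]
With $q=z^2+243z-432$, the discriminant in $\xi$ is
\[
-324\,v^4z^{-3}u\bigl((z+3)^2(z+48)u^2-2qu+z+432\bigr).
\]
It is not a square, the three coefficients are coprime, and no $x_i$ divides $\Sigma$. So $S$ is irreducible. Put $U=z(z+3)^2(z+48)u$. Then $S$ is birational over $\R$ to
\begin{align*}
-\eta^2&=U\bigl(U^2-2zqU+z^2(z+3)^2(z+48)(z+432)\bigr)\\
&=U\bigl((U-zq)^2-6912z^3(5z-49)\bigr).
\end{align*}
The discriminant of this Weierstrass equation is a constant times
\[
z^7(z+3)^4(z+48)^2(z+432)^2(5z-49),
\]
and the fibre at infinity has type $I_2^*$. The Euler number is $24$, so the minimal model is a K3 surface.

The surface $S$ meets the singular locus of $Y$ in finitely many points, which are listed in the next subsection. By adjunction its canonical class is trivial. On the minimal resolution of its normalization, $-K$ is thus represented by an effective $\Q$-divisor, coming from the conductor and the discrepancies. Since the surface is birational to a K3 surface, this divisor is zero. This proves the first assertion.

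For $U=27(3z-56)^2$ we have $zq-U=z^3+1728(5z-49)$. We therefore get a section $Q$ with
\[
\eta=3\sqrt{-3}\,(3z-56)\bigl(z^3-1728(5z-49)\bigr).
\]
Its complex conjugate $\bar Q$ is its opposite for the group law. Both are disjoint from the zero section. They meet the identity component of every finite fibre, because $U\neq0$ at $z=0,-3,-48,-432$. At infinity $U/z^3$ tends to the simple root of $Z(Z-1)^2$. So both meet the near component of the $I_2^*$ fibre, whose contribution to the height pairing is $1$. The height formulas \cite{Sh} give
\[
\langle Q,Q\rangle=4-1=3,\qquad -3=\langle Q,\bar Q\rangle=2-Q\cdot\bar Q-1 .
\]
Hence $Q\cdot\bar Q=4$, and $\delta=Q-\bar Q$ has square $-12$.
\end{proof}

\subsection{Seventeen rational curves}

The singular locus of $Y$ consists of the line $x_1=x_3=0$, the line $b=0$ in $E_1\cong\PP(2,3,4)$, and four isolated points. The surface $S$ meets it in nine points. Five of them are the following.
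\[
\begin{array}{l|c|c}
\text{point}&\text{monomial}&\text{type on }S\\\hline
o_4=[0:0:0:1]&x_4^2x_2&A_3\\
o_3=[0:0:1:0]&x_3^2x_4&A_2\\
e_2=\{x_2=x_4=0\}\subset E_0&x_3x_4&A_1\\
e_3=\{x_2=x_3=0\}\subset E_0&x_3x_4&A_2\\
e_3'=\{a=c=0\}\subset E_1&ab^2&A_2
\end{array}
\]
In each case the indicated monomial of the local equation shows that $S$ is smooth in the orbifold chart. The other four points have type $A_1$. They are given on the two lines by
\[
9x_4^2+150x_2^2x_4-143x_2^4=0,\qquad 49c^2-528a^2c+1344a^4=0 .
\]
Both quadratics have simple real roots. The five points of the table are toric quotient singularities over $\R$. Hence all fourteen exceptional curves over the nine points are real.

We define three real curves on $S$ by parametrizations.
\begin{align*}
C_1&:\ (x_1,a,b,c)=(\tau,-1,8,0),\\
C_2&:\ (x_1,x_2,x_3,x_4)=(1,\tau,\tau^2,\tau^3),\\
C_3&:\ (x_1,a,b,c)=\Bigl(\frac{(4\tau+1)(2\tau+3)}{10\tau+7},\,-1,\,\frac8\tau-16\tau,\,\frac{24(2\tau+1)(\tau+1)}\tau\Bigr).
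\end{align*}

\begin{lemma}\label{curves}
We have $T|_S=C_1+C_3$. The curves $C_1,C_2$ are smooth orbifold curves along which $S$ is orbifold-smooth. The intersection numbers are
\[
\begin{array}{c|cc|ccc}
&H&S&C_1&C_2&C_3\\\hline
C_1&0&-1/2&-3/2&0&0\\
C_2&5/12&-1/6&0&-7/12&1/3\\
C_3&2/3&0&0&1/3&-2/3
\end{array}
\]
On $\tilde S$, the three strict transforms and the fourteen exceptional curves are $(-2)$-curves with diagram $A_9+2A_2+4A_1$.
\end{lemma}

\begin{proof}
On $C_1$ the functions $x_2,x_3,x_4$ vanish at $\tau=1$ to orders $1,1,2$. So $C_1$ meets $E_0$ at $e_2$. It meets $E_1$ at $\tau=\infty$, in a smooth point of $Y$.

On $C_2$ we have $(a,b,c)=(\tau-1,\,(\tau-1)(7\tau-8),\,3\tau(\tau-1)^2)$. So $C_2$ meets $E_0$ in a smooth point for $\tau=0$, and passes through $e'_3$ for $\tau=1$ and through $o_4$ for $\tau=\infty$. The degrees of $(H_0,E_0,E_1)$ are
\[
(1,\tfrac12,1)\ \text{on }C_1,\qquad(\tfrac34,1,\tfrac13)\ \text{on }C_2 .
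\]
Both curves are transverse to $E_0,E_1$ in the charts. In the chart at $o_4$, the curve $C_2$ is $(\sigma^3,\sigma^2,\sigma)$. They are therefore smooth orbifold curves.

Along $C_1$, the derivative of \eqref{sigma} in $c$, with $x_1,a,d$ fixed, is $-192(\tau-1)^2$. Along $C_2$ we have $\partial\Sigma/\partial x_4=9\tau^2(\tau-1)^2$. In the blow-up charts at $C_1\cap E_1$ and $C_2\cap E_0$ these derivatives become $-192$ and $9$. With the table of singular points, this shows that $S$ is orbifold-smooth along both curves. Adjunction gives
\[
C_1^2=-2+\tfrac12,\qquad C_2^2=-2+\tfrac23+\tfrac34 .
\]

The curve $C_3$ passes through $o_3$ for $\tau=0$ and through $e_3'$ for $\tau=\infty$. Its parametrization is birational, because $\tau=0$ is the only preimage of $o_3$ and $x_1^3/b$ has a simple zero there. The poles $\tau=-7/10,\infty,0$ give $H_0\cdot C_3=1+1+\frac13$.

Both $C_1$ and $C_3$ lie on $T$, and $H_0\cdot T\cdot S=\frac{10}3=H_0\cdot(C_1+C_3)$. Any residual curve of $T|_S$ therefore lies in $E_0$ or $E_1$. On $E_0$ the equation of $S$ is irreducible of weight $5$, being linear in $x_4$ with coprime coefficients, while that of $T$ has weight $3$. On $E_1$,
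\[
7\Theta-3(49c^2-192a^2c+21ad)=4c(144a^2-35c)
\]
is prime to $\Theta$. Hence $T|_S=C_1+C_3$. This determines the degrees of $H,S,T$ on $C_3$, and gives
\[
C_1\cdot C_3=T\cdot C_1-C_1^2=0,\qquad C_3^2=-\tfrac23,\qquad C_2\cdot(C_1+C_3)=\tfrac13 .
\]

If a curve passes through an $A_{r-1}$ point, resolving this point lowers its square by at least $(r-1)/r$. Equality holds only if the strict transform meets the chain once, at an end. An irreducible curve on $\tilde S$ has square at least $-2$. So equality holds for each $C_i$ at each point found above, and the $C_i$ contain no other singular point.

The point $e_3'$ contributes at least $\frac13$ to $C_2\cdot C_3$, with equality only if the two curves meet opposite ends of its chain. Thus $C_2\cdot C_3=\frac13$ and $C_1\cdot C_2=0$. The sequence $o_4,C_2,e'_3,C_3,o_3$ now gives a chain of length $3+1+2+1+2=9$. The pair $C_1,e_2$ gives one $A_2$, and $e_3$ gives the other.
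\end{proof}

\subsection{Zariski decompositions}

Put $L_t=(H+tS)|_S$, so that $L_t^2=(1+36t-6t^2)/12$. The class $C_3'=C_3+\frac47C_2$ is orthogonal to $C_1$ and $C_2$, and has square $-\frac{10}{21}$. We have
\[
L_t\cdot C_1=-\frac t2,\qquad L_t\cdot C_2=\frac{5-2t}{12},\qquad L_t\cdot C'_3=\frac{19-2t}{21}.
\]
Let $L'_t$ be the projection of $\rho^*L_t$ to the orthogonal complement of the seventeen curves. Then
\begin{equation}\label{form}
(L'_t)^2=L_t^2+\frac{t^2}6+\frac{(2t-5)^2}{84}+\frac{(2t-19)^2}{210}=\frac{225-2(2t-9)^2}{30}.
\end{equation}
The classes $L'_t$ with $t\in\Q$ span a plane $M\subset NS(\tilde S)_\Q$. By \eqref{form}, thirty times the intersection form on $M$ is equivalent over $\Q$ to the norm form of $\Q(\sqrt2)$.

\begin{lemma}\label{nef}
Every class of $M_\R$ in the positive cone is nef, and the only curves orthogonal to it are the seventeen curves of Lemma \ref{curves}.
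\end{lemma}

\begin{proof}
Let $N\in M_\R$ be nef with $N^2>0$. Suppose that an eighteenth $(-2)$-curve $D$ is orthogonal to $N$. Complex conjugation fixes $M$ and the seventeen curves, which together span a space of dimension $19$. By Lemma \ref{k3}, $NS(\tilde S)_\Q$ is the direct sum of this space and $\Q\delta$.

If $\bar D\ne D$, then $\bar D$ is also orthogonal to $N$, so $D\cdot\bar D$ is $0$ or $1$. Then $D-\bar D\in\Q\delta$ has square $-4$ or $-6$. This is impossible, since $\frac13$ and $\frac12$ are not rational squares.

So $\bar D=D$. The eighteen curves form a Dynkin diagram, hence $D$ meets each of the seven chains at most once. Its projection $D_M$ to $M$ has negative square, and
\[
-30D_M^2=60-30r-20s-3i(10-i).
\]
Here $r$ and $s$ count the chains $A_1$ and $A_2$ met by $D$. The integer $i$ is the position at which $D$ meets $A_9$, or $0$ if it does not. The possible positive values of the right side are
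\[
60,\ 40,\ 30,\ 20,\ 10,\ 33,\ 13,\ 3,\ 12 .
\]
Each has odd valuation at one of the primes $3,5,13$. These primes are inert in $\Q(\sqrt2)$, so none of these numbers is a norm up to sign. This contradicts \eqref{form}.

By local finiteness of the walls, the nef classes therefore form an open and closed subset of the positive cone of $M_\R$. This subset contains $L'_0$, which is the nef class $\rho^*L_0$ plus an effective combination of the seventeen curves, and is orthogonal to them.
\end{proof}

Let $t_*=(18+15\sqrt2)/4$ be the positive root of \eqref{form}. It lies between $19/2$ and $10$. Write $y_+=\max(y,0)$ and set
\[
N_t=\frac t3C_1+\frac{(2t-5)_+}7C_2+\frac{(2t-19)_+}{10}C'_3,\qquad P_t=L_t-N_t .
\]

\begin{proposition}\label{zar}
For $0\le t<t_*$, the class $L_t$ is big, its Zariski decomposition is $P_t+N_t$, and
\[
P_t^2=\frac{225-2(2t-9)^2}{30}-\frac{(5-2t)_+^2}{84}-\frac{(19-2t)_+^2}{210}.
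\]
For $t>t_*$ it is not pseudo-effective.
\end{proposition}

\begin{proof}
For $19/2\le t\le t_*$ we have $\rho^*P_t=L'_t$, which is nef by Lemma \ref{nef}.

For $0\le t\le 19/2$, the class $L_t$ is a convex combination of $L_{19/2}$ and the nef and big class $L_0$. It is thus big, with negative part supported on $C_1\cup C_2\cup C_3$. That part is then determined by the intersection numbers with these curves, and it is $N_t$. The formula for $P_t^2$ follows from \eqref{form}.

For $t>t_*$, equation \eqref{form} gives $L_t\cdot P_{t_*}=-\frac2{15}(2t_*-9)(t-t_*)<0$.
\end{proof}

\section{Computation of multiplicities and proof of Theorem \ref{main}}

Fix $j\ge1$ and put $D_i=jH+iS$. Let $\mathcal F_i=\OO_Y(D_i)/\OO_Y(D_0)$ be the restriction of $\OO_Y(D_i)$ to the thickening $iS$. There are exact sequences
\begin{equation}\label{seq}
0\to\mathcal F_{i-1}\to\mathcal F_i\to\OO_S(D_i)\to0 .
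\end{equation}
Let $\pi:S\to\bar S$ contract $C_1$ and $C_2\cup C_3$. We view $\pi_*\mathcal F_i$ as a sheaf of vector spaces on $\bar S$.

\subsection{Extension of sections}

\begin{lemma}\label{lift}
The sequence \eqref{seq} stays exact after applying $\pi_*$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the preimage of an affine open subset of $\bar S$ containing at most one of the two points to which curves are contracted.

We first extend each $C_\nu\subset\Omega$ to an effective Cartier divisor, in the orbifold sense, on every thickening of $\Omega$. For $C_3$ we take $T$, since $C_1$ then does not meet $\Omega$. Let $C$ be $C_1$ or $C_2$, and suppose it has been extended to $lS$. Its local extensions to $(l+1)S$ form a torsor under
\[
\OO_C(C-lS)=\omega_C(-lS),
\]
where $\omega_C$ is the orbifold canonical bundle. The obstruction group $H^1(C,\omega_C(-lS))$ is dual to $H^0(C,\OO_C(lS))$. This is zero because $S\cdot C<0$. Call the extensions $\hat C_\nu$.

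Let $\sigma$ be a nonzero section of $\OO_S(D_i)$ on $\Omega$, and let $n_\nu$ be its order along $C_\nu$. Dividing by the equations of the curves gives a section $\sigma'$ of $D'=D_i-\sum n_\nu C_\nu$ that vanishes identically on no $C_\nu\subset\Omega$. Hence $D'\cdot C_\nu\ge0$. Also $S\cdot C_\nu\le0$ and $K_S=0$. The vanishing theorem gives
\[
H^1(\Omega,\OO_S(D'-lS))=0\qquad(l\ge0).
\]
So $\sigma'$ lifts step by step to a section of $D_i-\sum n_\nu\hat C_\nu$ on $iS$ over $\Omega$. Multiplying by the equations of the $\hat C_\nu$ gives a lift of $\sigma$.
\end{proof}

\subsection{Riemann--Roch}

\begin{lemma}\label{rr}
For $0\le i<jt_*$ we have
\[
H^1(\bar S,\pi_*\OO_S(D_i))=0,\qquad h^0(S,D_i)=\tfrac12j^2P_{i/j}^2+O(1),
\]
with a constant independent of $i$ and $j$.
\end{lemma}

\begin{proof}
By Lemma \ref{nef}, all curves contracted by $\rho$ are among the seventeen. Put $\tilde D=\lceil\rho^*(D_i|_S)\rceil$, so that $\rho_*\OO(\tilde D)=\OO_S(D_i)$. By Proposition \ref{zar},
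\[
\tilde D\equiv j\rho^*P_{i/j}+\tilde N,
\]
where $\tilde N$ is effective, supported on the seventeen curves, and has all its components orthogonal to $\rho^*P_{i/j}$.

By negative definiteness, every local section of $(\pi\rho)_*\OO(\tilde D)$ vanishes along $\tilde N$. So $\tilde D'=\tilde D-\lfloor\tilde N\rfloor$ has the same direct image on $\bar S$ as $\tilde D$. It is numerically the sum of the nef and big class $j\rho^*P_{i/j}$ and the fractional part $\{\tilde N\}$, which has normal crossing support. Its higher cohomology therefore vanishes. The Leray spectral sequence gives the first assertion. Riemann--Roch gives
\[
h^0(\tilde D')=2+\tfrac12j^2P_{i/j}^2+\tfrac12\{\tilde N\}^2,
\]
and the last term is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r=\lfloor jt_*\rfloor$. For $i>r$ we have $H^0(S,D_i)=0$, by Proposition \ref{zar}. Hence $h^0(Y,D_{10j})=h^0(Y,D_r)$.

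Lemmas \ref{lift} and \ref{rr} show by induction that $H^1(\bar S,\pi_*\mathcal F_i)=0$ for $i\le r$, and that
\[
h^0(\mathcal F_r)=\sum_{i=1}^rh^0(S,D_i).
\]
Since $H$ is pulled back from a surface, $h^0(Y,D_0)$ and $h^1(Y,D_0)$ are $O(j^2)$. Therefore
\[
h^0(Y,D_{10j})=\frac{j^3}2\int_0^{t_*}P_t^2\,dt+O(j^2).
\]
By Proposition \ref{zar} the integral is
\[
\frac{1539+1125\sqrt2}{60}-\frac{125}{504}-\frac{6859}{1260}=\frac{479+450\sqrt2}{24}.
\]
With \eqref{goal}, this proves the formula.

Suppose that $A_{6,2}$ is finitely generated. By (I1) so is its algebra of highest weight vectors. The part with $(\lambda_1,\lambda_2,m)\in\mathbb N\cdot(71,51,274)$ is the algebra of invariants of a torus, so it is finitely generated too. Its Hilbert function is then eventually a quasi-polynomial with rational coefficients. This contradicts the formula.
\end{proof}

\section{Study of the higher orders and proof of Theorem \ref{high}}

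Let $k\ge7$. If $A_{k,n}$ is finitely generated for some $n\ge k-1$, then so is $A_{k,k-1}$, and hence $A_{k,k}$ by (I2). Take the invariants of $SL_{k-1}$ acting on the last $k-1$ vectors. Since $\bigwedge^{k-1}V\cong V^*$, we find that
\[
R=\C[V\oplus V^*]^{G_k'}
\]
is finitely generated. We show that this is false.

Write $g=\sum g_it^i\in V$, and $\omega_i=\omega(t^i)$ for $\omega\in V^*$. The algebra $R$ has three gradings $(\alpha,\beta,w)$. The first two are the degrees in $g$ and in $\omega$. The third is defined by $w(g_i)=2-i$ and $w(\omega_i)=i-k+1$. Consider the linear subspace
\[
\Lambda=\{g_i=0\ \text{for }i\ge3,\quad\omega_i=0\ \text{for }i\le k-2\}.
\]

\begin{lemma}\label{cusp}
Every $P\in R$ of degree $(l,l,0)$ with $l>0$ vanishes on $\Lambda$.
\end{lemma}

\begin{proof}
The degrees force $P|_\Lambda=\gamma\,(g_2\omega_{k-1})^l$ for a constant $\gamma$. Take the point of $\Lambda$ with $g=t+t^2$, $\omega_k=1$ and $\omega_{k-1}=2$. Here $\omega(f)$ is the coefficient of $t^k$ in $(1+2t)f$.

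The element $\frac{t^2}{1+2t}\partial_t$ of the Lie algebra of $G'_k$ moves $g$ by $t^2$. It moves $\omega_{k-1}$ by $-(k-1)$ and fixes the other $\omega_i$. It is thus tangent to $\Lambda$ at this point. Invariance gives $\gamma\,l\,(1-\frac{k-1}2)=0$, so $\gamma=0$.
\end{proof}

\begin{lemma}\label{approach}
There are homogeneous elements of $R$, nonzero on $\Lambda$, whose degrees span rays converging to the ray of $(1,1,0)$.
\end{lemma}

\begin{proof}
Since $k\ge7$, we can define rational invariants
\[
x_j=j\binom{k-j}{j-1}^{-1}g_1^{2j}\,\frac{\omega(g^{k-j})}{\omega(g^k)},\qquad1\le j\le4 .
\]
Note that $\omega(g^k)=g_1^k\omega_k$. For $g=g_1t+st^2$, put $\theta_i=g_1^i\omega_{k-i}/\omega_k$. Then
\begin{align}
x_j&=j\binom{k-j}{j-1}^{-1}\sum_{i=0}^j\binom{k-j}{j-i}s^{j-i}\theta_i\notag\\
&=(k+1-2j)s^j+js^{j-1}\theta_1+\frac{j(j-1)}{k+2-2j}s^{j-2}\theta_2+\cdots.\label{theta}
\end{align}
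For $s=1$, the $\theta_1,\dots,\theta_4$ are affine coordinates on $\C^4$ centred at $(k-1,k-3,k-5,k-7)$. At this point the Euler field $\sum jx_j\partial_{x_j}$ has components
\[
\bigl(k-1,\ -2(k-2),\ 4(k-3),\ -8(k-4)\bigr)
\]
in these coordinates. So $\theta_4=0$ is a local chart of $\PP$ at the corresponding point $p_1$. We now form $Y$ as in Section \ref{blow}, with weights $1,2,3$ on $\theta_1,\theta_2,\theta_3$ in this chart.

A section $F$ of $(h;\mu_0,\mu_1)$ gives a rational invariant
\[
P=g_1^{-\mu_1}\omega_k^{\,h-\mu_0}F(x_1,\dots,x_4)
\]
of degree $(h-\mu_1,\ h-\mu_0,\ h-\mu_0-\mu_1)$. It is regular for $g_1\ne0$, because $F$ has ordinary degree at most $h-\mu_0$. Near a general point of $g_1=0$, the implicit function theorem lets us bring $g$ holomorphically to the form $g_1t+st^2$ with $s\neq0$. The pull-backs to $\C^4$ of the three chart coordinates are congruent to $\theta_1,\theta_2,\theta_3$ modulo $\theta_4$. Since $\theta_i=O(g_1^i)$, we get $F=O(g_1^{\mu_1})$. Hence $P\in R$.

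Let $\Pi\subset Y$ be the curve given by \eqref{theta} with $\theta_2=\theta_3=\theta_4=0$. Then $P|_\Lambda\ne0$ exactly when $F|_\Pi\ne0$.

We claim that $L=(2;1,1)$ is nef. Put $x_0=k+1$ and
\[
I=x_0x_4-4x_1x_3+3x_2^2,\qquad J=\det(x_{i+j})_{0\le i,j\le2}.
\]
These are the two classical invariants of the quartic $\sum\binom4jx_jZ^{4-j}$. They both vanish exactly when it has a triple root, that is, when it equals
\[
(Z+s)^3\bigl(x_0(Z+s)+4\sigma\bigr)
\]
for a pair $(s,\sigma)$, which is then unique. This says that $x_j=s^{j-1}(x_0s+j\sigma)$, which is the parametrization of $\Pi$ with $\sigma=\theta_1-2s$. In particular $\Pi$ meets $E_0$ only for $s=0$ and $E_1$ only for $\theta_1=0$. Each of $H_0,E_0,E_1$ has degree $1$ on it, so $L\cdot\Pi=0$.

Both $I$ and $J$ lie in the ideal $(\theta_2,\theta_3,\theta_4)$. At $p_1$ we have $x_2\ne0$ and
\[
\frac{\partial I}{\partial\theta_2}=12\Bigl(\frac7{k-6}-\frac6{k-4}-\frac1{k-2}\Bigr)>0 .
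\]
So $J+\gamma x_2I$ has order at least $3$ at $p_1$ for a suitable constant $\gamma$. The ordinary degrees of $I$ and $J+\gamma x_2I$ are at most $2$ and $3$. They are therefore sections of $2L$ and $3L$. Their common zeros lie in $\Pi\cup E_0\cup E_1$, and $L$ is ample on $E_0$ and $E_1$. This proves the claim.

Let $L''$ be ample. For every $l\ge1$, some multiple of $lL+L''$ has a section that is nonzero on $\Pi$. The class $L$ corresponds to the degree $(1,1,0)$, so letting $l\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
The image of $R$ in $\C[\Lambda]$ is a graded domain. If $R$ were finitely generated, the degrees of the nonzero homogeneous elements of this image would form a finitely generated monoid. Its cone would be rational polyhedral, hence closed, and would contain $(1,1,0)$ by Lemma \ref{approach}. The monoid would then contain a positive multiple of $(1,1,0)$. This contradicts Lemma \ref{cusp}.
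\end{proof}

\end{document}
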